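\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dd}{\mathcal{D}}
\newcommand{\Ch}{\mathsf{H}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Stafford's two-generator problem]{Stafford's two-generator problem for Cherednik algebras, enveloping algebras and Hamiltonian reductions}
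\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every one-sided ideal is generated by two elements in each of the following simple algebras: factors of enveloping algebras of algebraic Lie algebras, Cherednik algebras of smooth affine varieties, and factors of quantum Hamiltonian reductions of Weyl algebras. Over these algebras every finitely generated torsion module is cyclic, modules of rank at least two have free summands, and stably free modules of rank at least two are free.

The proof has two steps. We first show that these conclusions hold whenever the simplicity of the algebra can be verified in linearly bounded degree. We then establish such a bound in each case. For Cherednik algebras it comes from the $b$-functions of Bellamy, Etingof and Thompson, applied to the regular bimodule.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

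Modules over a simple Noetherian ring $A$ need few generators. Stafford showed in \cite{St76} that a left ideal needs at most $\operatorname{Kdim} A+1$ of them. In \cite{St78} he proved that over a Weyl algebra of characteristic zero two generators always suffice, and that stably free modules of rank at least two are free. He also conjectured that finitely generated torsion modules over a Weyl algebra are cyclic \cite[Conjecture~3.8]{St78}. Whether two generators suffice over every simple Noetherian ring is a long-standing question; see the test problems in \cite{GW}. Coutinho and Holland \cite{CH} obtained three generators for differential operators on smooth affine varieties. The survey \cite[Section~7]{Bel} proposes extending Stafford's results to quantized symplectic singularities.

We recall an announcement in 2026, to the best of our memory by C.~Albert, of a proof of the cyclicity conjecture for Weyl algebras, with an extension to smooth affine varieties. It uses characteristic varieties. We have not been able to consult it, and we claim no priority for those two cases. For the other algebras considered below, we know of no general bound independent of the dimension.

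\subsection{The main result}

Let $Q$ be the Goldie quotient ring of a simple Noetherian ring $A$. The \emph{rank} $\rk M$ of a finitely generated module $M$ is the length of $Q\otimes_A M$ divided by the length of $Q$. The module is \emph{torsion} if its rank is zero.

\begin{thm}\label{thm:main}
Let $A$ be a simple $\C$-algebra of one of the following kinds:
\begin{enumerate}
\item a factor of $U(\g)$, where $\g$ is the Lie algebra of a linear algebraic group;
\item a Cherednik algebra $\Ch_{\omega,\bc}(X,W)$, where the finite group $W$ acts effectively on a smooth irreducible affine variety $X$ and $\omega$ is Zariski locally trivial;
\item a factor of a quantum Hamiltonian reduction of a Weyl algebra by a connected reductive group;
\item a filtered quantization of an irreducible affine cone that is smooth and symplectic away from its vertex.
\end{enumerate}
Then the following hold for finitely generated left or right modules $M$.
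\begin{enumerate}
\item[(a)] If $M$ is torsion then it is cyclic.
\item[(b)] If $\rk M\le r$ for an integer $r$, then $M$ is generated by $r+1$ elements. In particular, every one-sided ideal is generated by two elements.
\item[(c)] If $\rk M\ge 2$ then $A$ is a direct summand of $M$.
\item[(d)] If $\rk M\ge 2$ and $M\oplus A\cong M'\oplus A$, then $M\cong M'$. In particular, stably free modules of rank at least two are free.
\end{enumerate}
Moreover, the stable rank of $A$ is at most two.
\end{thm}

The algebras need not be domains. Case (1) includes $U(\g)/P$ for every maximal ideal $P$ and every semisimple $\g$. Case (2) includes all simple rational Cherednik algebras. Case (3) includes the simple quantizations of quiver varieties and hypertoric varieties obtained by reduction. The number two cannot be lowered, since the first Weyl algebra has a stably free left ideal that is not principal.

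\subsection{Linearly simple algebras}

Filter $A$ by the powers $A_s$ of a finite-dimensional generating subspace. We call $A$ \emph{linearly simple} if there is a constant $C$ with
\[
A\,b\,A_{Cs}=A=A_{Cs}\,b\,A \qquad\text{for all } s\ge1 \text{ and } 0\ne b\in A_s .
\]
This is a mild weakening of the condition of the same name in \cite{AHJ}, which goes back to Bavula's filter dimension \cite{Bav}. In those works it is used to prove Bernstein's inequality and to study holonomic modules. We show that it controls all torsion modules.

\newtheorem*{introtorsion}{Theorem~\ref{thm:torsion}}
\begin{introtorsion}
Let $A$ be a Noetherian, linearly simple algebra of finite Gelfand--Kirillov dimension over an infinite field. If $M$ is a finitely generated torsion module and $d\in A$ is regular, then $M=Adx$ for some $x\in M$.
\end{introtorsion}

The generator is a general element $u$ of a large finite-dimensional subspace $E\subset M$. By counting, $u$ is killed by some $b\ne0$ whose degree is small compared with that of $E$. By a lemma of Flanders \cite{Fl} on linear maps of maximal rank, $bE\subset Au$. Linear simplicity then gives $Au=M$.

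\subsection{$b$-functions}

It remains to verify linear simplicity. Here we use two ideas from the work of Bellamy, Etingof and Thompson \cite{BET} on holonomic modules over Cherednik algebras.

The first is their functional equation, in which one fixed operator turns $f^{k+1}u$ into a multiple of $f^ku$ for all $k$. In \cite{BET} it is used to prove that direct images are holonomic. We apply it to the regular bimodule, where it shows that $f^k$ can be removed at a cost linear in $k$. This carries linear simplicity from the complement of a hypersurface to the whole variety. Two-sided functional equations of this shape were introduced for rings of differential operators by Jeffries and Lieberman \cite{JL}, in order to prove Bernstein's inequality.

The second idea, from \cite[Section~5.2]{BET} and \cite[Section~4.2]{Lo}, is to lift a module over a Hamiltonian reduction to a simple equivariant holonomic module. We again apply it to the regular bimodule.

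\subsection{The scope of the method}

We do not settle the problem for arbitrary simple Noetherian rings, and Example~\ref{ex:nonalg} shows that linear simplicity can fail. For quantizations of cones with non-isolated singularities, outside cases (1)--(3), we obtain only a conditional statement, Proposition~\ref{prop:cone}.

\subsection{Notation}

Modules are left modules unless stated otherwise. An element is \emph{regular} if it is neither a left nor a right zero-divisor. Products such as $A_ibA_j$ denote linear spans. We write $O(s)$ for a quantity bounded by $Cs$, where $C$ depends neither on $s\ge1$ nor on the element under consideration.

\section{Linearly simple algebras}

In this section we fix conventions and record two lemmas.

\subsection{Conventions}

Let $A$ be a finitely generated algebra over an infinite field $\kk$. A \emph{standard filtration} is one of the form $A_j=(A_1)^j$, where $A_1\ni1$ is a finite-dimensional generating subspace. Two filtrations are \emph{equivalent} if $A_j\subset A'_{O(j)}$ and $A'_j\subset A_{O(j)}$. All standard filtrations are equivalent. So is any filtration with $A_0=\kk$ whose associated graded algebra is finitely generated. The following notions depend only on this equivalence class.

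\begin{defn}
The algebra $A$ is \emph{linearly simple} if $AbA_{O(s)}=A=A_{O(s)}bA$ for all non-zero $b\in A_s$. It is \emph{strongly linearly simple} if $1\in A_{O(s)}bA_{O(s)}$ for all such $b$.
\end{defn}

The second condition implies the first, and both are unchanged on passing to $A^{\op}$.

\begin{lem}\label{lem:corner}
Let $A$ be simple and let $e\ne0$ be an idempotent. Then $A$ is linearly simple if and only if $eAe$ is.
\end{lem}

\begin{proof}
Write $1=\sum_i p_ieq_i$. Inserting this expression between consecutive factors of a product shows that $eAe$ is finitely generated and that $eA_je$ is equivalent to a standard filtration. If $b\in eAe$ and $AbA_r=A$, then $e\in (eAe)\,b\,(eA_re)$. Conversely, if $0\ne b\in A_s$ then $b'=eq_ibp_je\neq0$ for some $i,j$. If $e\in (eAe)\,b'\,(eA_{O(s)}e)$, then $1=\sum_i p_ieq_i\in AbA_{O(s)}$. The right-hand conditions follow by symmetry.
\end{proof}

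\subsection{Norms}

Let $Y$ be an irreducible complex affine variety, and give $\C[Y]$ a standard filtration.

\begin{lem}\label{lem:norm}
Let $0\ne g\in\C[Y]_s$.
\begin{enumerate}
\item[(i)] Fix a finite surjection $z\colon Y\to\mathbb{A}^n$. There exists $g'\in\C[Y]_{O(s)}$ such that $gg'=p(z)$, where $p$ is a non-zero polynomial of degree $O(s)$.
\item[(ii)] The order of vanishing of $g$ at a smooth point of $Y$ is $O(s)$, uniformly in the point.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i). Fix a basis of $\C(Y)$ over $\C(z)$. Let $h\in\C[z]$ be a common denominator for the matrices of multiplication by the generators of $\C[Y]$. The matrix of $h^sg$ has polynomial entries of degree $O(s)$. Hence so do the coefficients of its characteristic polynomial, and the constant term is non-zero. Now apply the Cayley--Hamilton theorem.

Part (ii). If $z$ is \'etale at $y$, then $\operatorname{ord}_yg\le\operatorname{ord}_{z(y)}p\le\deg p$. A general linear projection of $Y$ is finite and is \'etale at a given smooth point. So the smooth locus is covered by the \'etale loci of finitely many maps $z$.
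\end{proof}

\section{Torsion modules}

In this section we prove Theorem~\ref{thm:torsion}. Here and in Section~\ref{sec:structure}, $A$ is a Noetherian, linearly simple $\kk$-algebra of finite Gelfand--Kirillov dimension.

\subsection{Maps of maximal rank}

For vector spaces, the next lemma goes back to \cite{Fl}.

\begin{lem}\label{lem:flanders}
Let $T_0,T\colon P\to P'$ be homomorphisms between modules of finite length over a semisimple $\kk$-algebra. Suppose that, for every $t\in\kk$, the length of $\im(T_0+tT)$ is at most that of $\im T_0$. Then $T(\ker T_0)\subset\im T_0$.
\end{lem}

\begin{proof}
Put $I=\im T_0$. If the conclusion fails, there is a simple submodule $K\subset\ker T_0$ with $T(K)\not\subset I$. Then $T|_K$ is injective and $T(K)\cap I=0$. Choose a complement $P_0$ to $\ker T_0$ in $P$, and a projection $\pi$ of $P'$ onto $I\oplus T(K)$. For $t\ne0$, define $\Phi_t\colon P_0\oplus K\to I\oplus T(K)$ by
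\[
\Phi_t(y,y')=\pi(T_0+tT)(y+t^{-1}y')=T_0y+Ty'+t\,\pi Ty .
\]
Thus $\Phi_t=\Phi_0+t\Psi$, where $\Phi_0$ is an isomorphism. The kernels of the maps $\Phi_t$ are eigenspaces of $\Phi_0^{-1}\Psi$ for distinct eigenvalues, so only finitely many of them are non-zero. Since $\kk$ is infinite, $\Phi_t$ is injective for some $t\neq0$. For this $t$, the image of $T_0+tT$ has greater length than $I$, a contradiction.
\end{proof}

\subsection{Growth}

Let $M$ be a finitely generated torsion module. Fix a finite-dimensional generating subspace $M_0$ and put $M_j=A_jM_0$.

\begin{lem}\label{lem:growth}
For each integer $\lambda\ge1$ there are arbitrarily large $s$ with $\dim M_{\lambda s}<\dim A_s$.
\end{lem}

\begin{proof}
Put $h(j)=\dim A_j$ and $\kappa=\dim M_0$. By the Ore condition, some regular element $c$ kills $M_0$. Say $c\in A_l$ with $l\ge1$. For $m\in M_0$ the space $A_jm$ is a quotient of $A_j/A_{j-l}c$. Hence
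\[
\dim M_j\le\kappa\,\bigl(h(j)-h(j-l)\bigr)\qquad\text{for } j\ge l .
\]
Add these inequalities for $j=\lambda s+li$, where $1\le i\le\lfloor s/l\rfloor$. Since $M_{\lambda s}\subset M_j$ for each such $j$, we get
\[
\lfloor s/l\rfloor\,\dim M_{\lambda s}\le\kappa\, h((\lambda+1)s).
\]
If the lemma were false, $h((\lambda+1)s)/h(s)$ would tend to infinity. Then $h((\lambda+1)^i)$ would grow faster than any exponential function of $i$. This is impossible, because $h$ is bounded by a polynomial.
\end{proof}

\subsection{Cyclicity}

\begin{thm}\label{thm:torsion}
If $M$ is a finitely generated torsion module and $d\in A$ is regular, then $M=Adx$ for some $x\in M$. The analogous statement holds for right modules.
\end{thm}

\begin{proof}
Let $C$ be an integer as in the definition of linear simplicity. By Lemma~\ref{lem:growth}, we may choose $s$ so large that $d\in A_s$ and, with $r=2Cs$,
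\begin{equation}\label{eq:count}
\dim M_{r+2s}<\dim A_s .
\end{equation}
Put $E=dM_r\subset M_{r+s}$, and choose $u\in E$ for which $\dim A_su$ is maximal. By \eqref{eq:count}, there is a non-zero $b\in A_s$ with $bu=0$.

Let $u'\in E$. Since $u+tu'\in E$ for all $t\in\kk$, Lemma~\ref{lem:flanders} applies to the linear maps $a\mapsto au$ and $a\mapsto au'$ from $A_s$ to $M_{r+2s}$. It gives $bu'\in A_su$. Therefore
\[
bd\,M_r=bE\subset Au .
\]
Since $d$ is regular, $bd$ is a non-zero element of $A_{2s}$, and so $A\,bd\,A_r=A$. It follows that
\[
M=AM_0=A\,bd\,A_rM_0=A\,bd\,M_r\subset Au .
\]
As $u\in dM$, this proves the first statement. For the second, replace $A$ by $A^{\op}$.
\end{proof}

Taking $M=A/Ad$ gives the following identity.

\begin{cor}
For every regular $d\in A$ there exists $x\in A$ with $Ad+Adx=A$.
\end{cor}

\section{Module structure}\label{sec:structure}

In this section we deduce the remaining conclusions of Theorem~\ref{thm:main}. The passage from Theorem~\ref{thm:torsion} to these statements follows the pattern of \cite{St78}, with some extra care because $A$ may have zero-divisors.

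For $m\in M$, the set $\mathfrak{o}(m)=\{\varphi(m)\mid\varphi\in\Hom_A(M,A)\}$ is a right ideal. The element $m$ is \emph{unimodular} if $\mathfrak{o}(m)=A$. In that case $Am\cong A$ is a direct summand of $M$.

\begin{prop}\label{prop:unimodular}
Let $M$ be finitely generated with $\rk M\ge2$. If $m\in M$ and $a\in A$ satisfy $\mathfrak{o}(m)+aA=A$, then $m+aM$ contains a unimodular element.
\end{prop}

\begin{proof}
Write $M_Q=Q\otimes_AM$. The right ideal $\mathfrak{o}(y)+aA$ is the same for all $y\in m+aM$, so it equals $A$ for all such $y$.

\emph{Step 1.} Choose $m_1\in m+aM$ such that $Qm_1\subset M_Q$ has maximal length. We claim that $Qm_1\cong Q$. Suppose that $xm_1=0$ with $0\ne x\in Q$. Then $x$ kills $\mathfrak{o}(m_1)$, and hence $xa\ne0$. For $y\in M$, apply Lemma~\ref{lem:flanders} to the maps $q\mapsto qm_1$ and $q\mapsto qay$ from $Q$ to $M_Q$. This shows that $xaM\subset Qm_1$. Since $Qxa\cap A\ne0$ and $A$ is simple, $QxaA=Q$. Thus $M_Q=QxaM\subset Qm_1$, which contradicts $\rk M\ge2$.

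\emph{Step 2.} A complement to $Qm_1$ in $M_Q$ contains a copy of $Q$. After clearing a denominator, this copy is generated by some $m_2\in M$. Choose $Q$-linear maps $\psi_1,\psi_2\colon M_Q\to Q$ with $\psi_i(m_j)=\delta_{ij}$. Since $M$ is finitely generated, there are regular elements $d_i$ with $\psi_i(M)d_i\subset A$. We obtain $\varphi_1,\varphi_2\in\Hom_A(M,A)$ with $\varphi_i(m_j)=\delta_{ij}d_i$.

The right module $(aA+d_1A)/d_1A$ is finitely generated and torsion. By Theorem~\ref{thm:torsion}, it is generated by the class of $acd_2$ for some $c\in A$. Put $y=m_1+acm_2$. Then $\varphi_1(y)=d_1$ and $\varphi_2(y)=acd_2$, so $aA\subset\mathfrak{o}(y)$. Since $\mathfrak{o}(y)+aA=A$, the element $y$ is unimodular.
\end{proof}

\begin{thm}\label{thm:structure}
Conclusions \textup{(a)--(d)} of Theorem~\ref{thm:main} hold for every Noetherian, linearly simple algebra $A$ of finite Gelfand--Kirillov dimension over an infinite field. The stable rank of such an algebra is at most two.
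\end{thm}

\begin{proof}
By symmetry it suffices to treat left modules. Part (a) is Theorem~\ref{thm:torsion} with $d=1$.

Part (b). The module $M_Q$ is a quotient of $Q^r$. Clearing denominators, we find $m_1,\dots,m_r\in M$ that generate it. Then $M/\sum_iAm_i$ is torsion, hence cyclic. A left ideal has rank at most one.

Part (c) is Proposition~\ref{prop:unimodular} with $m=0$ and $a=1$. The bound on the stable rank is the same proposition with $M=A^2$.

Part (d). Let $(m,a)\in M\oplus A$ be the image of $(0,1)\in M'\oplus A$. Then $\mathfrak{o}(m)+aA=A$ and $M'\cong(M\oplus A)/A(m,a)$. Choose $m'\in M$ and $\varphi\in\Hom_A(M,A)$ such that $m_1=m+am'$ satisfies $\varphi(m_1)=1$. The automorphisms
\[
(y,c)\mapsto(y+cm',c),\qquad (y,c)\mapsto(y,c+\varphi(y)(1-a)),\qquad (y,c)\mapsto(y-cm_1,c),
\]
applied in this order, take $(m,a)$ to $(0,1)$. Hence $M'\cong M$. The statement on stably free modules follows by induction.
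\end{proof}

\section{$b$-functions}

In this section we prove that simple Cherednik algebras are linearly simple. From now on the base field is $\C$.

\subsection{Crossing a hypersurface}

Let $A$ be a finitely generated algebra, and let $f\in A$ be regular with $\ad f$ locally nilpotent. The powers of $f$ then form an Ore set. We regard $A$ as a module over $A\otimes A^{\op}$.

\begin{prop}\label{prop:cross}
Assume that $A$ is simple and that:
\begin{enumerate}
\item[(i)] the algebra $A^\circ=A[f^{-1}]$ is strongly linearly simple;
\item[(ii)] there exist $D\in(A\otimes A^{\op})[t]$ and $0\ne\beta\in\C[t]$ such that $D(k)\cdot f^{k+1}=\beta(k)f^k$ for all integers $k\ge0$.
\end{enumerate}
Then $A$ is strongly linearly simple.
\end{prop}

\begin{proof}
Filter $A^\circ$ by the powers of $A_1+\C f^{-1}$. Choose $m\ge1$ with $(\ad f)^mA_1=0$. For $a\in A_1$ and $k\ge0$,
\[
af^{-k}=\sum_{i<m}(-1)^i\binom{-k}{i}f^{-k-i}(\ad f)^i(a)\ \in\ f^{-k-m}A_c ,
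\]
where $c$ does not depend on $a$ or $k$. By induction $A^\circ_j\subset f^{-mj}A_{O(j)}$. Symmetrically, $A^\circ_j\subset A_{O(j)}f^{-mj}$.

Let $0\ne b\in A_s$. By (i), $1\in A^\circ_{O(s)}bA^\circ_{O(s)}$. Clearing denominators on both sides gives
\[
f^k\in A_{O(s)}\,b\,A_{O(s)}\qquad\text{for some } k=O(s).
\]
Fix $k_0\ge0$ larger than every integer root of $\beta$. We may assume $k\ge k_0$. The coefficients of $D$ lie in $A_l\otimes A_l$ for some $l$, so (ii) gives $f^j\in A_lf^{j+1}A_l$ for all $j\ge k_0$. Therefore $f^{k_0}\in A_{lk}f^kA_{lk}$. Finally, since $A$ is simple, $1\in A_{l'}f^{k_0}A_{l'}$ for some $l'$ independent of $b$. Combining the three inclusions proves the claim.
\end{proof}

\subsection{Cherednik algebras}

Let a finite group $W$ act effectively on a smooth irreducible affine variety $X$. Let $\Ch=\Ch_{\omega,\bc}(X,W)$ be the Cherednik algebra of \cite{Et}, in the notation of \cite[Section~2]{BET}. We assume that $\omega$ is Zariski locally trivial. The algebra $\Ch$ is generated by $\C[X]\rtimes W$ and finitely many Dunkl operators. It is Noetherian, because its associated graded algebra for the order filtration is $\C[T^*X]\rtimes W$. Every non-zero invariant function is regular in $\Ch$ and acts ad-nilpotently on each element.

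A parameter for a rational Cherednik algebra is \emph{regular} if all Verma modules are irreducible. This holds if and only if the algebra is simple; see \cite[Theorem~6.6]{BC} and \cite[Theorem~2.1]{Va}. We say that $\bc$ is \emph{regular everywhere} if, for each $x\in X$, its restriction to each irreducible factor of the reflection subgroup of $W_x\subset GL(T_xX)$ is regular. Such parameters satisfy \cite[Condition~5.13]{BET}. So the following is a case of \cite[Corollary~6.9]{BET}, whose hypotheses are supplied by Theorem~5.14 and Proposition~5.16 there.

\begin{thm}[Bellamy--Etingof--Thompson]\label{thm:BET}
Assume that $\bc$ is regular everywhere. Let $0\ne f\in\C[X]^W$, let $N$ be a holonomic $\Ch[f^{-1}]$-module, and let $u\in N$. There exist $D\in\Ch[t]$ and $0\ne\beta\in\C[t]$ such that $D(k)f^{k+1}u=\beta(k)f^ku$ for all $k\in\mathbb{Z}$.
\end{thm}

Choose a Noether normalization of $X/W$. This gives a finite $W$-invariant surjection $z=(z_1,\dots,z_n)\colon X\to\mathbb{A}^n$. Choose $0\ne f\in\C[z]$ such that, on $U=(f\ne0)\subset X$, the map $z$ is \'etale and $\omega$ is trivial. Then $W$ acts freely on $U$ and
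\[
\Ch[f^{-1}]\cong\dd(U)\rtimes W .
\]
In particular, $\Ch$ has finite Gelfand--Kirillov dimension.

\begin{lem}\label{lem:regular}
If $\Ch$ is simple then $\bc$ is regular everywhere.
\end{lem}

\begin{proof}
Let $\Ch_x$ be the rational Cherednik algebra of $(T_xX,W_x)$ with the restricted parameter. By \cite[Lemma~10.4(iii)]{BET}, it suffices to show that $\Ch_x$ is simple for every $x$.

Suppose that $I$ is a non-zero proper ideal of $\Ch_x$. Let $\delta$ be a non-zero invariant polynomial vanishing on the locus in $T_xX$ where $W_x$ does not act freely. Then $\Ch_x[\delta^{-1}]$ is simple, so $I$ contains a power of $\delta$. Hence $I$ contains a power of the ideal of the non-free locus. By \cite[Lemma~10.4(i)]{BET}, $I$ generates a proper ideal $\widehat I$ of the completion $\widehat{\Ch}_x$ at the origin.

The completion of $\Ch$ along the orbit $Wx$ is a matrix algebra over $\widehat{\Ch}_x$; see the proof of \cite[Lemma~3.11]{BET}. Since $f$ vanishes on the non-free locus of $X$, some power of $f$ lies in $\widehat I$. This power is killed by the homomorphism from $\Ch$ to matrices over $\widehat{\Ch}_x/\widehat I$. So $\Ch$ is not simple.
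\end{proof}

\begin{lem}\label{lem:open}
The algebra $B=\dd(U)\rtimes W$ is strongly linearly simple.
\end{lem}

\begin{proof}
Let $\partial_i$ be the lift of $\partial/\partial z_i$ to $U$. The $z_i$ and $\partial_i$ commute with $W$. Moving derivatives and group elements to the right, we write a non-zero $b\in B_s$ as
\[
b=\sum_{\alpha,w}g_{\alpha,w}\,\partial^\alpha w,\qquad |\alpha|=O(s),\quad g_{\alpha,w}\in\C[U]_{O(s)} .
\]
Choose $\alpha$ with $|\alpha|$ maximal such that some $g_{\alpha,w}$ is non-zero. Multiplying $b$ on the right by a group element, we may assume that $g=g_{\alpha,1}\ne0$. Applying $\prod_i(\ad z_i)^{\alpha_i}$ shows that $b'=\sum_wg_{\alpha,w}w$ lies in $B_{O(s)}bB_{O(s)}$.

Since $W$ acts freely, there are fixed functions $a_i,a_i'\in\C[U]$ with $\sum_ia_i\,w(a_i')=\delta_{w,1}$. Then $\sum_ia_ib'a_i'=g$. Multiply $g$ by $f^{O(s)}$ to obtain an element of $\C[X]_{O(s)}$, and apply Lemma~\ref{lem:norm}(i). This shows that $B_{O(s)}bB_{O(s)}$ contains a non-zero polynomial $p(z)$ of degree $O(s)$. Taking $O(s)$ commutators with the $\partial_i$ produces a non-zero constant.
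\end{proof}

\begin{thm}\label{thm:cherednik}
If $\Ch$ is simple then it is strongly linearly simple.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:cross} and Lemma~\ref{lem:open}, we need only the functional equation. The algebra $\Ch^{\op}$ is a Cherednik algebra of $(X,W)$. Its twist differs from $-\omega$ by a linear combination of classes of line bundles, so it is Zariski locally trivial. Thus $\Ch\otimes\Ch^{\op}$ is a Cherednik algebra of $(X\times X,W\times W)$, and $\Ch$ is a holonomic module over it, with singular support along the diagonal. For these facts see \cite[Section~3.1 and the proof of Corollary~5.19]{BET}.

By Lemma~\ref{lem:regular}, applied to $\Ch$ and to $\Ch^{\op}$, the parameter of $\Ch\otimes\Ch^{\op}$ is regular everywhere. Apply Theorem~\ref{thm:BET} to the function $f\otimes1$, the module $N=\Ch[f^{-1}]$ and the element $u=1$. The resulting equation is condition (ii) of Proposition~\ref{prop:cross}.
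\end{proof}

\section{Quantum Hamiltonian reduction}

In this section we treat case (3) of Theorem~\ref{thm:main}. Weyl algebras carry the Bernstein filtration throughout.

\subsection{Simple holonomic modules}

\begin{prop}\label{prop:holonomic}
Let $L$ be a simple holonomic module over a Weyl algebra $S$, and let $0\neq v\in L$. Then $v\in S_{O(s)}\,y$ for every non-zero $y\in S_sv$.
\end{prop}

\begin{proof}
Let $S$ have $2m$ generators. The characteristic variety of $L$ is a cone of dimension $m$ in a symplectic space of dimension $2m$. The symplectic group is transitive on lines, so a general Lagrangian subspace meets this cone only at the origin. We may therefore choose linear generators $x_i,\partial_i$ of $S$ such that $\gr L$, and hence $L$, is finitely generated over $\C[x]$. Then $L$ is an integrable connection on $\mathbb{A}^m$. It is projective, hence free, over $\C[x]$.

Fix a basis $e_1,\dots,e_\rho$ and write $\partial_je_i=\sum_la_{jil}e_l$ with $a_{jil}\in\C[x]$. The coordinates of $y$ have degree $O(s)$. The $\C(x)$-spans of $\{\partial^\alpha y:|\alpha|\le j\}$ increase strictly with $j$ until they are stable under all the $\partial_i$. Since $L$ is simple, the span for $j=\rho-1$ is all of $\C(x)\otimes_{\C[x]}L$.

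Choose $\rho$ independent vectors among the $\partial^\alpha y$ with $|\alpha|<\rho$, and let $p$ be their determinant. It is a non-zero polynomial of degree $O(s)$. By Cramer's rule, $pe_i\in S_{O(s)}y$ for all $i$. For any polynomial $q$ we have
\[
\frac{\partial q}{\partial x_j}\,e_i=\partial_j(qe_i)-\sum_la_{jil}\,qe_l .
\]
So $p$ can be replaced by any of its first derivatives, at a cost in degree that does not depend on $p$. After $\deg p$ steps we obtain $e_i\in S_{O(s)}y$ for all $i$. The claim follows.
\end{proof}

\subsection{Lifting the regular bimodule}

Let $G$ be a connected reductive group and $(V,\Omega)$ a symplectic representation, with quadratic moment map $\mu\colon V\to\g^*$. Let $R$ be the Weyl algebra of $V$ and $\mu^*\colon\g\to R$ the quantum comoment map. For a character $\chi$ of $\g$, put $\g_\chi=\{\mu^*(\xi)-\chi(\xi)\mid\xi\in\g\}$. Since $G$ is reductive, $(R\g_\chi)^G=(\g_\chi R)^G$. The quantum Hamiltonian reduction is $R^G/(R\g_\chi)^G$.

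The following lemma is a case of results in \cite[Section~4.2]{Lo}. We include a proof.

\begin{lem}\label{lem:isotropic}
Let $\Gamma$ be the variety of pairs $(p,q)\in\mu^{-1}(0)\times\mu^{-1}(0)$ on which all $G$-invariant polynomials agree. Then $\dim\Gamma\le\dim V$.
\end{lem}

\begin{proof}
Fix a maximal torus of $G$. For $(p,q)\in\Gamma$, the closures of $Gp$ and $Gq$ contain the same closed orbit. By the Hilbert--Mumford criterion, there are cocharacters $\lambda,\lambda'$ of the torus and elements $g,g',\gamma\in G$ with
\begin{equation}\label{eq:HM}
\lim_{t\to0}\lambda(t)gp=\gamma\cdot\lim_{t\to0}\lambda'(t)g'q .
\end{equation}
There are countably many pairs $(\lambda,\lambda')$. So each component of $\Gamma$ is dominated by a smooth variety $Z$ of tuples $(p,q,g,g',\gamma)$ satisfying \eqref{eq:HM} for one fixed pair.

Let $y\colon Z\to\mu^{-1}(0)$ be a morphism. The defining property of $\mu$ shows that $y^*\Omega$ is unchanged when $y$ is translated by a morphism $Z\to G$. If $y$ takes values in the non-negative weight spaces of $\lambda$, then $y^*\Omega$ is also unchanged when $y$ is replaced by its limit, because $\Omega$ pairs opposite weights. Hence \eqref{eq:HM} gives $p^*\Omega=q^*\Omega$ on $Z$. Thus every component of $\Gamma$ is isotropic in $(V\times V,\Omega\oplus-\Omega)$.
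\end{proof}

\begin{thm}\label{thm:QHR}
Every simple factor $A$ of $R^G/(R\g_\chi)^G$ is strongly linearly simple.
\end{thm}

\begin{proof}
Write $A=R^G/P$, and let $A_j$ be the image of $R_j^G$. The associated graded algebra is a factor of $\C[V]^G$, so this filtration is equivalent to a standard one.

Let $S=R\otimes R^{\op}$, which is a Weyl algebra. Let $N$ be the $S$-module with one generator $v$ and relations
\[
\g_\chi v=v\g_\chi=0,\qquad Pv=0,\qquad av=va\quad(a\in R^G).
\]
Its characteristic variety lies in $\Gamma$, so $N$ is holonomic by Lemma~\ref{lem:isotropic}.

The group $G\times G$ acts rationally on $S$ and on $N$, fixing $v$. Taking invariants is exact, and $P$ contains $(R\g_\chi)^G=(\g_\chi R)^G$. Hence $a\mapsto av$ is an isomorphism $A\cong N^{G\times G}$. The Lie algebra of $G\times G$ acts on $N$ through elements of $S$, by the first two relations. Since $G$ is connected, every $S$-submodule of $N$ is $G\times G$-stable.

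Let $L$ be a simple quotient of $N$, and let $\bar v\ne0$ be the image of $v$. The map $A\to L$, $a\mapsto a\bar v$, is a non-zero map of $R^G$-bimodules. It is injective because $A$ is simple.

Let $0\ne b\in A_s$. Proposition~\ref{prop:holonomic} gives $D\in S_{O(s)}$ with $D\cdot b\bar v=\bar v$. Both $b\bar v$ and $\bar v$ are invariant, so we may replace $D$ by its projection to $S^{G\times G}$. This projection lies in $R^G_{O(s)}\otimes R^G_{O(s)}$. Therefore $1\in A_{O(s)}bA_{O(s)}$.
\end{proof}

\section{Applications}

In this final section we treat the remaining cases and complete the proof of Theorem~\ref{thm:main}.

\subsection{Enveloping algebras}

The next argument is essentially the one used by Gabber to prove Bernstein's inequality for algebraic Lie algebras; see \cite[Chapter~9]{KL}.

\begin{prop}\label{prop:envelope}
Let $\g$ be the Lie algebra of a connected linear algebraic group $G$. Every simple factor $A$ of $U(\g)$ is linearly simple.
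\end{prop}

\begin{proof}
Let $A_s$ be the image of $U(\g)_s$, and include the matrix entries of the adjoint representation among the generators of $\C[G]$. Let $0\ne b\in A_s$, and let $E\subset A_s$ be the $G$-submodule generated by $b$.

For a linear form $\varphi$ on $A_s$, the function $\gamma\mapsto\varphi(\gamma\cdot b)$ lies in $\C[G]_s$. By Lemma~\ref{lem:norm}(ii), it is either zero or vanishes at the identity to order at most $Cs$, for a fixed $C$. So a form that kills $\ad(U(\g)_{Cs})b$ kills $E$. It follows that
\[
E=\ad(U(\g)_{Cs})\,b\subset A_{Cs}\,b\,A_{Cs}.
\]
Since $E$ is stable under $\ad\g$, the space $AE=EA$ is a non-zero two-sided ideal, and so it equals $A$. Hence $AbA_{Cs}=A=A_{Cs}bA$.
\end{proof}

\subsection{Quantizations of cones}

Let $A$ be a filtered algebra with $A_0=\C$ such that $\gr A$ is a finitely generated commutative domain. Suppose that $[A_i,A_j]\subset A_{i+j-d}$ for some $d\ge1$. Then $X=\Spec\gr A$ is a Poisson cone, and $A$ is a \emph{filtered quantization} of $X$. Let $X^\circ$ be the set of smooth points at which the bracket is non-degenerate.

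\begin{prop}\label{prop:cone}
Assume that the characteristic variety of every non-zero finitely generated left or right $A$-module meets $X^\circ$. Then $A$ is linearly simple. The assumption holds if $A$ is simple and infinite-dimensional and $X^\circ\supset X\setminus\{0\}$.
\end{prop}

\begin{proof}
Let $a_1,\dots,a_l\in A$ lift homogeneous generators of $\gr A$. Let $0\ne b\in A_s$, with symbol $\sigma$. By Lemma~\ref{lem:norm}(ii), $\sigma$ vanishes to order at most $Cs$ at every point of $X^\circ$. At such a point the Hamiltonian vector fields of the generators span the tangent space. So some iterated Poisson bracket of $\sigma$ with at most $Cs$ generators does not vanish there.

The corresponding iterated commutators of $b$ with the $a_i$ all lie in one left ideal $J=AbA_{O(s)}$. Hence the characteristic variety of $A/J$ misses $X^\circ$, and $J=A$. The right-hand condition is proved in the same way.

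For the last statement, a finitely generated module with characteristic variety $\{0\}$ is finite-dimensional. A simple infinite-dimensional algebra has no such module.
\end{proof}

Suppose that $A$ is simple and that $X$ has finitely many symplectic leaves, each with finite algebraic fundamental group. Then the assumption of Proposition~\ref{prop:cone} would follow from \cite[Theorem~1.1(1)]{Lo}. A gap in the proof of that theorem is reported in the introduction of \cite{BET}, so we do not use it.

\subsection{Proof of Theorem~\ref{thm:main}}

Each algebra in the statement is finitely generated, Noetherian and of finite Gelfand--Kirillov dimension. It is linearly simple by Proposition~\ref{prop:envelope}, Theorem~\ref{thm:cherednik}, Theorem~\ref{thm:QHR} or Proposition~\ref{prop:cone}, respectively. (If the cone in case (4) is a point, then $A=\C$.) Now apply Theorem~\ref{thm:structure}. \qed

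\begin{cor}
The conclusions of Theorem~\ref{thm:main} also hold for the spherical subalgebra of a simple Cherednik algebra as in case \textup{(2)}. They hold for every simple symplectic reflection algebra of a wreath product $\Gamma^n\rtimes S_n$, where $\Gamma\subset SL_2(\C)$ is finite.
\end{cor}

\begin{proof}
Use Lemma~\ref{lem:corner} and Theorem~\ref{thm:structure}. For the second statement, the spherical subalgebra is a quantum Hamiltonian reduction of a Weyl algebra by \cite{EGGO}, so Theorem~\ref{thm:QHR} applies to it.
\end{proof}

\subsection{An example}

Linear simplicity makes the map $A_s\to\Hom_\C(M_{Cs},M_{(C+1)s})$ injective for every non-zero finitely generated module $M$. It therefore implies Bernstein's inequality $2\operatorname{GKdim}M\ge\operatorname{GKdim}A$, as in \cite{Bav,AHJ}. This limits the reach of the method.

\begin{example}\label{ex:nonalg}
Let $n\ge2$, and let $\theta_1,\dots,\theta_n\in\C$ be linearly independent over $\mathbb{Q}$. Let $A=\C[t_1^{\pm1},\dots,t_n^{\pm1}][\partial]$ with $[\partial,t_i]=\theta_it_i$. This is a simple factor of the enveloping algebra of a non-algebraic Lie algebra. It has Gelfand--Kirillov dimension $n+1$, while the module $A/\sum_iA(t_i-1)$ has dimension one. So $A$ is not linearly simple. Its left ideals are nevertheless generated by two elements, by \cite{St76}, since its Krull dimension is one.
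\end{example}

\begin{question}
Are finitely generated torsion modules cyclic over every simple Noetherian algebra of finite Gelfand--Kirillov dimension?
\end{question}

\end{document}
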